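\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Pes}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
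\title[Dynamical Manin--Mumford for affine curves]{The dynamical Manin--Mumford problem for affine curves in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the curves of $\C^N$, for arbitrary $N$, that contain infinitely many preperiodic points of a regular polynomial endomorphism or of a regular polynomial automorphism. Assume that one branch of the curve at infinity avoids the cycles that are critical of maximal order. This is automatic for a Zariski dense open set of endomorphisms and for all plane automorphisms. For an endomorphism we prove that the curve is preperiodic, as predicted by Zhang. For an automorphism we prove that it is fixed by a time-reversing involution of an invariant surface. We also obtain results with no assumption at infinity. In particular, a regular automorphism of $\C^3$ has finitely many periodic points on every algebraic curve.
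\end{abstract}
\maketitle

\section{Introduction}

By Raynaud's theorem \cite{Ra}, a subvariety of an abelian variety in which torsion points are dense is a torsion coset. Zhang \cite{Zh} conjectured a dynamical analogue: a subvariety in which the preperiodic points of a polarized endomorphism are dense should be preperiodic. There are exceptions coming from algebraic groups \cite{GTZ}. The conjecture is settled for split maps of $(\PP^1)^N$ \cite{GNY}, and there are results for very general maps \cite{Fa} and for general pairs \cite{GT}.

For individual polynomial maps that do not split, the main results concern the plane. Dujardin, Favre and Ruggiero \cite{DFR} treated regular endomorphisms of $\C^2$ and curves having a point at infinity that is not eventually superattracting. Gauthier and Zhang \cite{GZ} proved the conjecture of Dujardin and Favre \cite{DF} for H\'enon maps: a curve with infinitely many periodic points is the fixed locus of a reversing involution. We extend both theorems to every dimension, and we allow superattracting points at infinity.

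\medskip

Let $f$ be a polynomial self-map of $\C^N$ of degree $d\ge2$, and let $H_\infty=\PP^N\setminus\C^N$. We consider two classes of \emph{regular maps}.
\begin{itemize}
\item \emph{Regular endomorphisms}: $f$ extends to an endomorphism of $\PP^N$. Put $A=H_\infty$.
\item \emph{Regular automorphisms}, or H\'enon--Sibony maps: $f$ is an automorphism, and the indeterminacy loci $I^\pm$ of $f^{\pm1}$ are disjoint. Put $A=I^-$ and $d_\pm=\deg f^{\pm1}$. By \cite{Si}, $f^{\pm1}(H_\infty\setminus I^\pm)=I^\mp$, and $d_+^a=d_-^b$, where $a=\dim I^-+1$, $b=\dim I^++1$ and $a+b=N$.
\end{itemize}
In both cases $f$ induces an endomorphism $g$ of $A$ with $g^*\OO(1)=\OO(d)$. A cycle of $g$ is \emph{maximally critical} if none of its points $o$ satisfies
\begin{equation}\label{eq:ord}
\mm_o^{\,e}\subset (g^n)^*\mm_o\cdot\OO_{A,o}\qquad\text{for some $n$ with $g^n(o)=o$ and some $e<d^n$.}
\end{equation}
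On such a cycle $g^n$ has multiplicity at least $d^n$ for every multiple $n$ of the period. For a rational map $g$ of $\PP^1$ these are just the exceptional cycles. A branch at infinity of a curve is \emph{ordinary} if its orbit does not land on a maximally critical cycle. For automorphisms we ask this for both $f$ and $f^{-1}$.

\begin{mainthm}\label{thm:A}
Let $f$ be a regular endomorphism of $\C^N$, and let $C\subset\C^N$ be an irreducible curve containing infinitely many preperiodic points.
\begin{enumerate}
\item If $C$ has an ordinary branch, then $C$ is preperiodic.
\item If $C$ is not preperiodic, then an iterate of $C$ lies in a periodic subvariety $X$ of dimension at least two such that the normalization of $\overline X$ has a point at infinity that is totally invariant under an iterate of $f$.
\end{enumerate}
\end{mainthm}

For $g$ in a Zariski dense open set, some iterate $g^n$ has all its multiplicities smaller than $d^n$ \cite[\S5.4]{DS}. So, for all $N$ and $d$, there is a Zariski dense open set of regular endomorphisms for which Zhang's conjecture holds for every affine curve.

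For an automorphism, let $\Delta_C=\{(c,c):c\in C\}$. Call $C$ a \emph{mirror} if the Zariski closure $Y$ of the orbit of $\Delta_C$ under $f\times f^{-1}$ has dimension two. Exchanging the factors is then an involution of $Y$ that fixes $\Delta_C$ pointwise and conjugates $f\times f^{-1}$ to its inverse. The first projection semiconjugates this reversible system to the restriction of $f$ to an invariant surface containing $C$.

\begin{mainthm}\label{thm:B}
Let $f$ be a regular automorphism of $\C^N$, and let $C$ be an irreducible curve with an ordinary branch. Then $C$ contains infinitely many periodic points if and only if it is a mirror.
\end{mainthm}

If $N=2$, then $I^\pm$ are points and every branch is ordinary. Together with the geometric lemmas of \cite[\S2]{GZ}, Theorem~\ref{thm:B} is then the theorem of Gauthier and Zhang. The next result needs no hypothesis at infinity.

\begin{mainthm}\label{thm:C}
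Let $f$ be a regular automorphism of $\C^N$.
\begin{enumerate}
\item Let $C$ be an irreducible curve containing infinitely many periodic points, and let $W$ be the Zariski closure of its orbit. Then the closure of the orbit of $\Delta_C$ under $f^a\times f^{-b}$ has dimension less than $2\dim W$.
\item If $N\ge3$ and $I^+$ or $I^-$ is a point, then every algebraic curve contains only finitely many periodic points. This applies to all regular automorphisms of $\C^3$.
\end{enumerate}
\end{mainthm}

The corresponding Bogomolov statements also hold. Call $C$ \emph{small} if it contains infinitely many preperiodic points, or if $f$ and $C$ are defined over $\Qb$ and $C$ contains a sequence of distinct points whose canonical heights tend to $0$. For an automorphism the canonical height is the sum of the forward and backward heights \cite{Ka}. We prove the three theorems for small curves. What we do not obtain is the full classification when no branch is ordinary.

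\medskip

The theorems rest on one estimate. Let $\iota:\hat C\to\PP^N$ be the normalization of the closure of $C$, and put $\gamma_n=f^n\circ\iota$. For a point $p\in\hat C$ at infinity, let $a_n(p)=\ord_p\gamma_n^*\mm_{\gamma_n(p)}$ be the multiplicity of $\gamma_n$ at $p$.

\begin{mainthm}\label{thm:D}
Let $f$ be a regular map, $C$ a small curve and $p$ any branch at infinity. Then the sequence $\gamma_n(p)$ is eventually periodic, and $a_n(p)\ge\delta d^n$ for some $\delta>0$ and all $n$.
\end{mainthm}

Section~\ref{sec:red} deduces the main results from this bound and from a relation between B\"ottcher coordinates. The bound is what makes an algebraization argument possible at a superattracting point, where orbits may a priori converge much more slowly than their degrees grow.

Over a number field, Theorem~\ref{thm:D} is proved by contradiction in three steps. If it fails, then far from the origin the curves $f^n(C)$ spread along an invariant subvariety $E\subset A$ of positive dimension. The vanishing of the height forces them to do so according to the equilibrium measure of $E$ (Sections~\ref{sec:heights} and~\ref{sec:equi}). This measure is expanding, so long paths in $f^n(C)$ follow orbits in $E$ very closely. The two-constants theorem then shows that a rescaled limit of $f^n(C)$ satisfies algebraic equations depending on a point of $E$ (Section~\ref{sec:disc}). Finally these equations define an invariant family of subvarieties, which we show cannot exist. This last step and the passage to $\C$ occupy Section~\ref{sec:end}.

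Several ingredients come from earlier work. The use of $\Delta_C$ and of a B\"ottcher relation is due to \cite{GZ}. Lemma~\ref{lem:alg} is a variant of Xie's algebraicity criterion \cite{Xi}. Lemma~\ref{lem:zero} is in \cite{DFR} for plane endomorphisms, and the converse in Theorem~\ref{thm:B} follows the idea of \cite[Proposition~7.1]{DF}. The shadowing argument is modelled on the stable manifolds of Bedford and Jonsson \cite{BJ}. Yang and Zheng \cite{YZ} use essentially the same hypothesis on multiplicities for the dynamical Mordell--Lang problem, along with limits of the semivaluations of branches and a count of colengths.

\section{Reduction to the bound on multiplicities}\label{sec:red}

In this section we admit Theorem~\ref{thm:D} and Proposition~\ref{prop:bott} below.

\subsection{Conventions}
Let $S=\iota^{-1}(H_\infty)$, and let $f_h$ be the homogeneous part of top degree of $f$. If $f$ is an automorphism and $\gamma_n(p)\in I^+$ for $1\le n\le n_0$, then the order of the pole of $\gamma_0$ at $p$ is divisible by $d_-^{n_0}$. So in all cases $\gamma_n(S)\subset A$ for large $n$. After shifting the index $n$, we assume this for all $n\geq0$. Then
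\[
\gamma_n^*H_\infty=d^nD,\qquad D=\sum_{p\in S}m_p\,p,
\]
and $a_n(p)$ is nondecreasing in $n$. We freely shift $n$ again and replace $f$ by an iterate. In this way the Zariski closure of the orbit of $C$ can be made irreducible and invariant.

\subsection{An algebraization lemma}
Let $(\OO,\mm)$ be the local ring of a $k$-dimensional variety at a point, and let $u\in\mm$ be a nonzerodivisor. Filtering by powers of $u$ gives
\begin{equation}\label{eq:length}
\dim\OO/(\mm^\lambda,u^b)\le b\dim\OO/(\mm^\lambda,u)\le\big(\mult(\OO/u)+o(1)\big)\,b\lambda^{k-1}\qquad(\lambda\to\infty).
\end{equation}
An \emph{arc} is a nonconstant holomorphic germ from $(\C,0)$.

\begin{lem}\label{lem:alg}
Let $X$ be an irreducible projective variety of dimension $k\ge1$, and let $\OO$ be its analytic local ring at $o$. Let $\gamma_n:\hat C\to X$ be morphisms of degree $O(d^n)$, sending $p$ to $o$ with multiplicity at least $\delta d^n$, whose images are Zariski dense in $X$.
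\begin{enumerate}
\item There is $c>0$ such that, for large $\lambda$, any ideal of $\OO$ vanishing to order at least $\lambda d^n$ along $\gamma_n$ for all $n$ has colength at least $c\lambda^k$.
\item Choose an arc $\alpha$ in each local branch of $X$ at $o$. There is no sequence $u_i\in\OO$ with $\ord_p(u_i\circ\gamma_n)\ge\delta d^{n+i}$ for all $n,i$ and $\ord(u_i\circ\alpha)=o(d^i)$ for each of these arcs.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m$ be the integer part of a small fixed multiple of $\lambda$. A form of degree $m$ lying in the ideal vanishes on every $\gamma_n(\hat C)$, hence on $X$. This gives (1).

For (2) we use the Izumi--Rees theorem \cite{Re}: in an analytically irreducible local ring, $\mult(\OO/u)$ is at most a constant times the $\mm$-adic order of $u$. That order is at most the order along any arc. Summing over the branches gives $\mult(\OO/u_i)=o(d^i)$. Apply \eqref{eq:length} to the ideal $(\mm^{bd^i},u_i^b)$, with $i$ large and $b\to\infty$. This contradicts (1).
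\end{proof}

\begin{lem}\label{lem:contract}
Let $C$ be a small curve with an ordinary branch $p$, and let $X$ be the closure of its orbit, assumed irreducible and invariant. Then $f$ contracts a component of $\overline X\cap H_\infty$ to a point.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:D} we may assume that $\gamma_n(p)=o$ for all $n$, and that \eqref{eq:ord} holds with $n=1$. Then $\ord(g\circ\alpha)\le e\ord\alpha$ for every arc $\alpha$ in $(A,o)$. If the conclusion fails, every branch of $\overline X$ at $o$ contains an arc $\alpha\subset H_\infty$ with $f\circ\alpha$ nonconstant. Thus $\ord(f^i\circ\alpha)=O(e^i)$. Let $u_i$ be a general linear combination of the coordinates of $f^i$ in a chart centered at $o$. It vanishes to order at least $a_{n+i}(p)$ along $\gamma_n$, contradicting Lemma~\ref{lem:alg}(2).
\end{proof}

\subsection{Endomorphisms}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
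Let $X$ be as above and $k=\dim X$. Since $f$ is finite, Lemma~\ref{lem:contract} gives $k=1$ under the hypothesis of (1). So $C$ is preperiodic.

For (2), let $k\ge2$ and let $p$ be any branch, with $\gamma_n(p)=o$ fixed. Apply Lemma~\ref{lem:alg}(1) to the powers of $(f^i)^*\mm_o$. It shows that this ideal of $\OO_{\overline X,o}$ has Samuel multiplicity at least $c'd^{ki}$. Hence, on the normalization, $f^i$ has local degree at least $c''d^{ki}$ at some point above $o$. These points form a finite invariant set, and $f$ has degree $d^k$. So along some cycle all local degrees equal $d^k$, and this cycle is totally invariant.
\end{proof}

\subsection{Automorphisms}
Let $f$ be a regular automorphism, and let $f_h^-$ be the top part of $f^{-1}$.

\begin{lem}\label{lem:deg}
Let $W\subset\C^N$ be irreducible of dimension $k\ge1$, with $\deg f^n(W)$ bounded for $n\in\Z$. Then $\overline W\cap H_\infty\not\subset I^+$. If $f$ contracts a component of $\overline W\cap H_\infty$ to a point, then $d_+=d_-^{k-1}$. In particular $k\ne1$.
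\end{lem}

\begin{proof}
If $\overline W\cap H_\infty\subset I^+$, then $\deg f^{-n}(W)=d_-^{kn}\deg W$, which is unbounded.

Let $V\subset\C^N$ be the cone over a contracted component, so that $f_h(V)$ is a line. For general linear forms $\ell_i$ and constants $c_i$, consider on $V$ the equations
\[
\ell_1\circ f_h^n=c_1,\qquad \ell_i\circ(f_h^-)^n=c_i\quad(2\le i\le k).
\]
The first one cuts out $d_+^{n-1}$ fibers of $f_h|_V$. The map $f_h^-$ is finite on each of them, because $(f_h,f_h^-)$ is finite. It sends them into the cone over $I^+$, where $f_h^-$ vanishes only at the origin. So there are at least $(d_+d_-^{k-1})^{n-1}$ isolated solutions.

As $V$ is a component of the limit of $\tau^{-1}W$ when $\tau\to\infty$, these solutions persist. They give as many isolated solutions on $W$ of a system $\ell_1\circ f^n=c_1'$, $\ell_i\circ f^{-n}=c_i'$. B\'ezout's theorem on $f^{-n}(W)$ bounds their number by $O(d_+^{2n})$. On $f^n(W)$ it gives the bound $O(d_-^{2n(k-1)})$. Hence $d_+=d_-^{k-1}$.
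\end{proof}

Put $f_+=f^a$ and $f_-=f^{-b}$, and let $d$ now denote their common degree. Let $C$ be small and $p\in S$. After replacing $(a,b)$ by a multiple, the maps $\gamma_n^\pm=f_\pm^{n+1}\circ\iota$ send $p$ to fixed points $o^\pm\in I^\mp$, with multiplicities $a_n^\pm$. Choose linear forms $x,y$ not vanishing at $o^+,o^-$ respectively. Scale them so that $x\circ f_+/x^d$ and $y\circ f_-/y^d$ equal $1$ at these points. Let $t$ be a coordinate at $p$.

\begin{prop}\label{prop:bott}
There are integers $r,s\ge1$ such that, for all $n\ge0$,
\[
(x\circ\gamma_n^+)^r/(y\circ\gamma_n^-)^s=1+O\big(t^{\min(a_n^+,a_n^-)}\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(1) We may assume $W$ irreducible. Near $o^+$, the function $1/(x\circ f_+^i)$ has a $d^i$-th root $z_i$, equal to $1/x$ times a unit with value $1$ at $o^+$. Define $z_i'$ near $o^-$ in the same way, and put $u_i=z_i^r-(z_i')^s$ on $\overline W\times\overline W$.

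Along $(\gamma_n^+,\gamma_n^-)$, the quotient $z_i^r/(z'_i)^s$ equals $1$ at $p$. By Proposition~\ref{prop:bott} and Theorem~\ref{thm:D}, its $d^i$-th power is $1+O(t^{\delta d^{n+i}})$. So $u_i$ vanishes there to order at least $\delta d^{n+i}$. On the other hand, along an arc of $\overline W\times\{o^-\}$ whose first projection is not contained in $H_\infty$, the order of $u_i$ is finite and independent of $i$. By Lemma~\ref{lem:alg}(2), the forward orbit of $\Delta_C$ is not dense in $W\times W$. By Noetherianity it has the same closure as the full orbit.

(2) Say $I^-$ is a point. By Lemma~\ref{lem:deg}, $d_+=d_-^{N-1}$, and $\C^N$ is the only subvariety of positive dimension whose iterates have bounded degree. Suppose $C$ is small, so that $W=\C^N$. Let $Y$ be a component of the closure in (1). It is periodic and dominates both factors. The iterates of a fiber of either projection are again fibers, so they have bounded degree. Hence both projections are generically finite.

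Dynamical degrees are preserved by generically finite semiconjugacies \cite{DN}. Applied to $(f_+\times f_-)^{-1}$ on $Y$, this gives $d_-^a=d_+^b$. Since also $d_+^a=d_-^b$, we get $d_+=d_-$, so $N=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $C$ be small, with orbit closure $W$ of dimension $k$. Lemmas~\ref{lem:contract} and~\ref{lem:deg}, applied to $f$ and to $f^{-1}$, give $d_+=d_-^{k-1}$ and $d_-=d_+^{k-1}$. So $k=2$ and $a=b$. By Theorem~\ref{thm:C}(1), the closure $Y$ of the orbit of $\Delta_C$ under $F=f\times f^{-1}$ has dimension at most $3$. By Lemma~\ref{lem:deg}, no fiber of $Y\to W$ has a component of dimension one. Hence $\dim Y=2$.

Conversely, let $C$ be a mirror with finitely many periodic points. We may assume $Y$ irreducible. Lift $F$ to the minimal resolution $\tilde Y$ of the normalization of $Y$. Let $\Gamma\subset \tilde Y$ be a curve dominating $\Delta_C$, and put $\Gamma_n=F^n(\Gamma)$. By Lemma~\ref{lem:deg} these curves are distinct. Compactify $\tilde Y$ smoothly, so that $\pi_j=f^j\circ\mathrm{pr}_1$ extends to a morphism to $\PP^N$ for $j=-1,0,1$. For large $n$, the $\pi_j$ send the boundary points of $\Gamma_n$ to $I^-$ and those of $\Gamma_{-n}$ to $I^+$. So $\Gamma_n\cdot\Gamma_{-n}$ counts the intersections of $\Gamma$ and $\Gamma_{2n}$ inside $\tilde Y$.

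These intersection points and their images under $F^{-2n}$ lie above periodic points of $C$, hence in a fixed finite subset of $\Gamma$. For large $n$ they are therefore periodic. By Arnold's theorem \cite{Ar,SY}, the local intersection numbers of a germ of curve with the iterates of another one under a local biholomorphism are bounded, when finite. Thus $\Gamma_n\cdot\Gamma_{-n}$ is bounded.

Normalize the classes of $\Gamma_{\pm n}$ by their degrees, which tend to infinity, and take limits $\theta_\pm$. These are nonzero nef classes with $\theta_+\cdot\theta_-=0$. By the Hodge index theorem they are proportional. Every component of $\pi_0^*H_\infty$ is sent into $I^-$ by $\pi_1$ or into $I^+$ by $\pi_{-1}$, so it is orthogonal to $\theta_-$ or to $\theta_+$. Hence $\theta_+$ is orthogonal to the big and nef class $\pi_0^*H_\infty$, which is impossible.
\end{proof}

\section{Heights and Green functions over a number field}\label{sec:heights}

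Until \S\ref{sec:spec}, the map $f$ and the small curve $C$ are defined over a number field $\K\subset\C$, which we enlarge when needed. The inclusion defines a place $v_0$, which we take to be non-real. We write $n_v$ for the weights in the product formula.

\subsection{Green functions}
\begin{lem}\label{lem:growth}
There are constants $c_v\geq0$, almost all zero, such that on $\hat C\setminus S$
\begin{equation}\label{eq:growth}
\big|\log^+\|\gamma_{n+1}\|_v-d\log^+\|\gamma_n\|_v\big|\le c_v\qquad(n\ge0).
\end{equation}
\end{lem}

\begin{proof}
Put $b_n=\log^+\|\gamma_n\|_v$. The upper bound on $b_{n+1}$ is clear. The lower bound follows from the Nullstellensatz when $f$ is an endomorphism or $n=0$. For an automorphism, the Nullstellensatz applied to $(f_h,f_h^-)$ gives $c$, zero for almost all $v$, such that $b_{n+1}\ge db_n-c$ or $b_{n-1}\ge d_-b_n-c$. Take $c_v\ge d^2c$ and argue by induction. In the second case, $b_n\ge db_{n-1}-c_v$ gives $(d+1)b_n\le dc+c_v$. Then $db_n-c_v\le0\le b_{n+1}$.
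\end{proof}

So $G_v=\lim d^{-n}\log^+\|\gamma_n\|_v$ exists and $|d^nG_v-\log^+\|\gamma_n\|_v|\le c_v$. The $G_v$ define a semipositive adelic metric on $L=\OO(D)$. Its curvature measures are $\mu_v=\ddc G_v$, and its height is $\hat h=\lim d^{-n}h\circ\gamma_n\ge0$.

\begin{lem}\label{lem:zero}
The function $G_v$ vanishes on the support of $\mu_v$, and $\hat h$ vanishes on $S$. If $Q\neq0$ is a regular function on $\hat C\setminus S$ defined over $\K$, then, counting zeros with multiplicity,
\begin{equation}\label{eq:mahler}
\sum_vn_v\int\log|Q|_v\,d\mu_v=\sum_vn_v\sum_{z\notin S,\ Q(z)=0}G_v(z).
\end{equation}
\end{lem}

\begin{proof}
Since $\hat h\ge0$ and $C$ is small, Zhang's inequalities \cite{Zh} give $\bar L^2=0$. The formula of Chambert-Loir and Thuillier \cite{CLT}, for the section $1$ of $L$, reads $\bar L^2=\hat h(D)+\sum n_v\int G_v\,d\mu_v$. All terms are nonnegative, so they vanish. The same formula for the rational section $Q$ then gives \eqref{eq:mahler}.
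\end{proof}

By Northcott's theorem, $\gamma_0(p)$ is thus preperiodic for all $p\in S$.

\subsection{A Jensen inequality}
We work at $v_0$ and write $G,\mu$ for $G_{v_0},\mu_{v_0}$. Let $U$ be a component of $\{G>0\}\cup S$, and let $S_U=S\cap U$. Let $g_q$ be the Green function of $U$ with pole $q$. By Lemma~\ref{lem:zero},
\[
G=\sum_{q\in S_U}m_qg_q\quad\text{on }U.
\]
Let $G_U$ be $G$ on $U$ and $0$ elsewhere. On $\hat C\setminus S$ put $\omega=\ddc G_U\le\mu$ and $\omega_t=\ddc\max(G_U,t)$. These are the harmonic measures of $U$ and of $U\cap\{G>t\}$ seen from $\sum m_q\delta_q$. By the maximum principle there is $\kappa_0>0$ with
\begin{equation}\label{eq:harnack}
g_q\ge\kappa_0G\quad\text{on }U\cap\{G\le1\}.
\end{equation}

Identify forms $P$ of degree $m$ in $x_0,\dots,x_N$ with polynomials of degree at most $m$, where $H_\infty=\{x_0=0\}$. Let $\nu_{n,q}(P)\ge0$ be the order at $q$ of the section $\gamma_n^*P$. Let $K_v$ be the set of points $x$, over complete extensions of $\K_v$, with $\log^+\|f^j(x)\|_v\le c_v$ for all $j\ge0$. Every $\gamma_n$ maps $\{G_v=0\}$ into $K_v$.

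\begin{lem}\label{lem:jensen}
Let $P$ be a form of degree $m$ over $\K$. Suppose that $\log|P|_v\le M_v$ on $K_v$, with almost all $M_v$ zero. Put $M=M_{v_0}$ and $\hgt=\deg D\cdot\sum n_vM_v/n_{v_0}$. If $P\circ\gamma_n\ne0$, then
\begin{equation}\label{eq:jensen}
M-\log|P\circ\gamma_n|+md^nG=\sum_{q\in S_U}\nu_{n,q}(P)\,g_q+F_n\quad\text{on }U,
\end{equation}
where $F_n\ge0$ and $\int F_n\,d\omega_t\le\hgt$ for all $t>0$. Also $\int(M-\log|P\circ\gamma_n|)\,d\omega\le\hgt$.
\end{lem}

\begin{proof}
Put $Q=P\circ\gamma_n$. The Poisson--Jensen formula gives \eqref{eq:jensen}. Here $F_n$ is the harmonic extension of $M-\log|Q|\geq0$ from $\partial U$, plus the Green potential of the zeros of $Q$ in $U\setminus S$. It is superharmonic, so
\[
\int F_n\,d\omega_t\le\sum m_qF_n(q)=\int(M-\log|Q|)\,d\omega+\sum_{z\in U\setminus S,\ Q(z)=0}G(z).
\]
The right side increases if we replace $\omega$ by $\mu$ and $U$ by $\hat C$. It is then at most $\hgt$ by \eqref{eq:mahler}.
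\end{proof}

\subsection{The B\"ottcher relation}
\begin{proof}[Proof of Proposition~\ref{prop:bott} over a number field]
By our normalization,
\[
x\circ\gamma_n^+\sim(\alpha t^{-m_+})^{d^n},\qquad y\circ\gamma_n^-\sim(\beta t^{-m_-})^{d^n}
\]
for some $\alpha,\beta\in\K^\times$. So the Green functions satisfy $G_v^+=\log|\alpha t^{-m_+}|_v+o(1)$ and $G_v^-=\log|\beta t^{-m_-}|_v+o(1)$ at $p$. Choose $r,s$ with $rm_+=sm_-$.

Consider the maps whose coordinates are the $r$-th powers of those of $\gamma_n^+$ and the $s$-th powers of those of $\gamma_n^-$. They satisfy \eqref{eq:growth}, and the associated height has small points. So Lemma~\ref{lem:zero} applies to their Green functions $\max(rG_v^+,sG_v^-)$. The height of $p$ is the Weil height of $\alpha^r/\beta^s$, so this number is a root of unity. After multiplying $r$ and $s$ by its order, it equals $1$.

At $v_0$, the function $rG^+-sG^-$ is now harmonic near $p$ and vanishes at $p$. Its absolute value is harmonic as well, because $\max(rG^+,sG^-)$ is harmonic on a punctured neighborhood of $p$. So it is zero. Thus $G^\pm=\log|\Phi_\pm|$ with $\Phi_+\sim\alpha t^{-m_+}$, $\Phi_-\sim\beta t^{-m_-}$ and $\Phi_+^r=\Phi_-^s$.

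The functions $x\circ\gamma_n^+/\Phi_+^{d^n}$ are holomorphic and uniformly bounded near $p$, and equal $1$ at $p$. So each Taylor coefficient of their logarithms $\Lambda_n$ is bounded in $n$. On the other hand $\Lambda_{n+j}\equiv d^j\Lambda_n$ modulo $t^{a_n^+}$ for all $j\geq0$. Hence $\Lambda_n\equiv0$ modulo $t^{a_n^+}$. The same holds for $y$, and the result follows.
\end{proof}

\section{Equidistribution at infinity}\label{sec:equi}

Fix $p\in S$, and let $U$ be the component containing it. We may assume that $\gamma_n(p)=o$ for all $n$. Until \S\ref{sec:spec} we suppose, for a contradiction, that
\begin{equation}\label{eq:absurd}
\liminf_{n\to\infty} d^{-n}a_n(p)=0.
\end{equation}

\subsection{Limit valuations}
Let $w_n=(d^{-n}\nu_{n,q})_{q\in S_U}$. We view it as a point of the compact metrizable space of tuples of $[0,\infty]$-valued functions on forms over $\Qb$. Then $w_{n+1}=\sigma w_n$ for the continuous map $\sigma w(P)=d^{-1}w(P\circ f)$. Every limit point $w=(w_q)$ is a tuple of semivaluations with $w_q(x_0)=m_q$.

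The forms with $w_q(P)>0$ define an irreducible variety $E_q(w)$. It lies in $A$, because $x_0$ divides $P\circ f$ whenever $P$ vanishes on $A$. The forms with $w_q(P)=\infty$ define the closure of an irreducible variety $X(w)\subset\C^N$. Finite values of $w_{n,q}(P)$ are at most $\deg P\deg D$. So, along a sequence converging to $w$, the condition $w_q(P)=\infty$ means that eventually $P\circ\gamma_n=0$. In particular $X(w)$ does not depend on $q$. We have
\[
g(E_q(w))=E_q(\sigma w),\qquad f(X(w))=X(\sigma w),
\]
and $E_q(w')\subset E_q(w)$, $X(w')\subset X(w)$ for limit points $w'$ near $w$.

Let $a(w)$ be the minimum of $w_p$ on linear forms vanishing at $o$. It is continuous and $a(\sigma w)\ge a(w)/d$. By \eqref{eq:absurd} it vanishes at some limit point, hence on a whole backward orbit of limit points, hence on some minimal compact invariant set $\MM$ of limit points. By minimality, the dimensions of $E_q(w)$ and $X(w)$ are constant on $\MM$, so these varieties are locally constant.

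Pass to an iterate and to a compact invariant subset of $\MM$. We may then assume that $E_q=E_q(w)$ and $X=X(w)$ are independent of $w\in\MM$ and invariant. Put $E=E_p$. It contains $o$, and $E\neq\{o\}$ because $a=0$ on $\MM$. So
\[
\dim E\ge1.
\]

Call a sequence of integers $n\to\infty$ \emph{admissible} if $w_{n+j}$ tends to $\MM$ for every $j\in\Z$. Such sequences exist: take one along which $w_n$ converges to a point of $\MM$, and shift it by a slowly growing amount. For large admissible $n$ we have $\gamma_n(\hat C)\subset\overline X$. A given polynomial that is nonzero on $X$ is eventually nonzero on $\gamma_n(\hat C)$.

\begin{lem}\label{lem:center}
We have $E_q=E$ for all $q\in S_U$. There are $C_0,\delta>0$ such that, for large admissible $n$,
\begin{equation}\label{eq:near}
\dist(\gamma_n,E)\le C_0\exp(-2\delta d^nG)\quad\text{on }U.
\end{equation}
\end{lem}

\begin{proof}
Let $w\in\MM$, and let $P$ be a form of degree $m$. Suppose that $S'=\{q:w_q(P)>0\}$ is neither empty nor equal to $S_U$. Put $Q=P^l+x_0\ell^{lm-1}$, with $\ell$ a general linear form and $l$ large. Then $w_q(Q)=m_q$ for $q\in S'$, and $w_q(Q)=0$ otherwise.

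Let $w_n\to w$, and consider $\log|Q\circ\gamma_n|-lmd^nG$ on the level $d^nG=R$ of $U$. By \eqref{eq:harnack} and \eqref{eq:jensen} for $P$, it is at most $-R+O(1)$ if $l$ is large. By \eqref{eq:harnack} and Lemma~\ref{lem:jensen} for $Q$, its mean is at least $-(1-\kappa_0)R-O(1)$. The constants do not depend on $R$, a contradiction.

So each $w_q$ is bounded below on $\MM$ by a positive constant on generators of the ideal of $E$. Now \eqref{eq:near} follows from \eqref{eq:jensen} and the \L ojasiewicz inequality.
\end{proof}

\subsection{The limit measure}
Let $\mu_E$ be the equilibrium probability measure of the polarized map $g|_E$.

\begin{prop}\label{prop:equi}
Let $\varphi\ge0$ be a smooth function on $\PP^N(\C)$, and let $\eps>0$. For every large $R$, along every admissible sequence,
\[
\limsup_n\int\varphi\circ\gamma_n\,d\omega_{R/d^n}\le\deg D\cdot\Big(\int\varphi\,d\mu_E+3\eps\Big).
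\]
\end{prop}

\begin{proof}
Put $I=\int\varphi\,d\mu_E$. Give $\OO(1)|_E$ its canonical metrics, for which $E$ has height zero. Apply Yuan's volume estimate and Minkowski's theorem \cite[\S3.2]{Yu} to the metric multiplied by $e^{\tau\varphi}$ at $v_0$, with $\tau>0$ small. They give $m\geq1$ and a nonzero section $s\in H^0(E,\OO(m))$ over $\K$ with
\[
\log\|s\|_{v_0}\le m\tau(I+\eps-\varphi),\qquad \|s\|_v\le1\quad(v\ne v_0).
\]
We first extend a power of $s$ to a polynomial that is almost as small on all the sets $K_v$.

Choose $\dim E+1$ linear forms $\ell_i$ with no common zero on $E$. Let $y=(\ell_i\circ f^j)_i$, and let $\bar y$ be its homogeneous part of degree $d^j$. After replacing $s$ by a power, $d^j$ divides $m$ and $s$ is the restriction of a form $\tilde s$ in $x_1,\dots,x_N$. On the cone over $E$, the function $s$ is integral over $\K[\bar y]$. Let $\Pi(\bar y,T)$ be its minimal polynomial. Write the remainder of $T^l$ modulo $\Pi$ as $\sum_i b_{l,i}(\bar y)T^i$, and put
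\[
P_l=\sum_i b_{l,i}(y)\,\tilde s^{\,i}.
\]
This polynomial has degree $lm$, and its top part restricts to $s^l$ on $E$.

The roots of $\Pi(\eta,\cdot)$ are the values of $s$ on the fiber $\bar y=\eta$ of the cone. On $K_v$ the vector $y$ is bounded independently of $j$. On the cone, $\|\bar y\|_v$ is comparable to the $d^j$-th power of the canonical norm, again uniformly in $j$. So for $\eta\in y(K_v)$ the roots are bounded by
\[
\rho_v=\sup\|s\|_v\cdot\exp(mc_v'/d^j),
\]
where the $c_v'$ are independent of $j$ and almost all zero. The $b_{l,i}$ are homogeneous polynomials of degree $l-i$ in the roots, with integer coefficients whose total size is polynomial in $l$. Hence $\log|P_l|_v\le l\log\rho_v+o(l)$ on $K_v$, and $|P_l|_v\le1$ outside a finite set of places independent of $l$. For $j$ and then $l$ large, Lemma~\ref{lem:jensen} therefore applies to $P=P_l$ with
\[
M=lm\tau(I+2\eps),\qquad \hgt\le lm\tau(I+3\eps)\deg D.
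\]

On the level $d^nG=R$, with $R$ large, $\gamma_n$ is close to $E$ by \eqref{eq:near}. Since $d^nG=d^{-i}\log\|f^i\circ\gamma_n\|+O(d^{-i})$ for every $i$, the quantity $|P\circ\gamma_n|e^{-lmd^nG}$ is close to the value of $\|s^l\|_{v_0}$ at a nearby point of $E$. So the left side of \eqref{eq:jensen} is at least $lm\tau\,\varphi\circ\gamma_n$ there. Finally $P$ is nonzero on $E$, so $\nu_{n,q}(P)=o(d^n)$ for all $q$. Integrating \eqref{eq:jensen} against $\omega_{R/d^n}$ concludes the proof.
\end{proof}

\section{A limit disc and its equations}\label{sec:disc}

A complex point of a variety over $\Qb$ is called \emph{generic} if it lies in no proper subvariety defined over $\Qb$.

\subsection{Shadowing}
The measure $\mu_E$ is mixing, integrates the logarithm of the distance to any proper subvariety, and has positive Lyapunov exponents. See \cite{BD}, and \cite{Gu} applied to a resolution of $E$. Put $\kappa(e)=2\|D(g|_E)(e)^{-1}\|$. After passing to an iterate, we have $\int\log\kappa\,d\mu_E<\log\theta$ for some $\theta<1$.

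By the \L ojasiewicz inequality there is a function $r\le1$ on $E$, a constant times a power of the distance to a proper subvariety, such that
\begin{equation}\label{eq:inverse}
\dist(x,e)\le\kappa(e)\dist(g(x),g(e))\qquad\text{if }x\in E\text{ and }\dist(x,e)\le r(e).
\end{equation}
Both $\log\kappa$ and $\log r$ are integrable.

\begin{prop}\label{prop:shadow}
Let $\eps>0$. There is a compact set $\Pes$ of generic points of $E$ with the following property. For every large $R$ and every $j_1$, there is an admissible sequence of $n$ for which every point $y$, outside a set of $\omega_{R/d^n}$-measure $\eps$, is joined to the level $d^nG=R^2$ by a path $\Gamma\subset U$ such that, for some $e\in\Pes$,
\begin{equation}\label{eq:shadow}
\dist(\gamma_{n+j}(z),g^j(e))\le\exp(-\delta d^jR)\qquad(z\in\Gamma,\ 0\le j\le j_1).
\end{equation}
\end{prop}

\begin{proof}
It suffices to get an exceptional set of measure $O(\eps)$. For $e\in E$ write $e_j=g^j(e)$, $\kappa_j=\kappa(e_j)$ and $r_j=r(e_j)$. Let $L_0$ be a Lipschitz constant for $f$ near $A$.

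\emph{Step 1: good orbits in $E$.} By Birkhoff's theorem there are a constant $C_1$ and a compact set $\Pes$ of generic points, of measure at least $1-\eps$, on which
\[
r_j^{-1}\le C_1^{j+1},\qquad \prod_{i\le j}(1+L_0)(1+\kappa_i)\le C_1^{j+1}\qquad(j\ge0).
\]
Apply Birkhoff's theorem in the natural extension. It gives $\eta>0$ such that, for every $J$,
\[
\eta\,\kappa_j\cdots\kappa_{J-1}\le\theta^{J-j}r_j/6\qquad(0\le j<J)
\]
on a compact set $\Pes_J\subset\Pes$ of measure at least $1-2\eps$. Put $\eps_j=C_0\exp(-2\delta d^jR)$, and define
\[
B_J=\eta,\qquad B_j=\eps_j+\kappa_j(B_{j+1}+L_0\eps_j).
\]
For $e\in\Pes_J$ we get $B_j\le\theta^{J-j}r_j/6+\sum_{i\ge j}\eps_iC_1^{i+1}$. If $R$ is large, then $B_j\le r_j/3$ for all $j<J$. If moreover $J$ is large, then $B_j\le\exp(-\delta d^jR)$ for $j\le j_1$.

\emph{Step 2: paths with small image.} Start a Brownian motion at $q\in S_U$, chosen with probability proportional to $m_q$. Its first visit to $\{G=t\}$ has law proportional to $\omega_t$. For $\tau<\tau'$, consider the part of the path between its first visits to the levels $d^nG=\tau'$ and $d^nG=\tau$.

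Let $\ell$ range over the linear forms $x_i$, $x_i+x_j$ and $x_i+\sqrt{-1}\,x_j$. The functions $Y=|\ell\circ\gamma_n|^2e^{-2d^nG}$ are subharmonic on $U$ and uniformly bounded. They determine $\gamma_n\in\PP^N$ in a uniformly Lipschitz way. Along the path, each $Y$ is a nonnegative submartingale. The expectation of its increasing part is the expected increment of $Y$. The expectation of its quadratic variation is at most the expected increment of $Y^2$. Put
\[
\psi_n(\tau)=\sum_\ell\int(Y+Y^2)\,d\omega_{\tau/d^n},
\]
a bounded nonincreasing function of $\tau$. By Doob's inequality there is $\eps'>0$, depending on $\eta$ and $\eps$, with the following property. If $\psi_n(\tau)-\psi_n(\tau')\le3\eps'$, then with probability at least $1-\eps$ the image of our path under $\gamma_n$ has diameter at most $\eta/2$.

Let $\psi(\tau)$ be the supremum of $\limsup\psi_n(\tau)$ over all admissible sequences. It is nonincreasing. Take $J$ so large that also $\psi(d^JR)<\psi(\infty)+\eps'$. Admissibility is invariant under shifts. So for every $R'>R$ there is an admissible sequence with
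\[
\psi_{n+J}(d^JR)-\psi_{n+J}(d^JR')\le3\eps'.
\]
For these $n$, let $\Gamma$ be the part of the path going from its first point $y'$ on the level $d^nG=R'$ to its first point $y$ on the level $d^nG=R$. With probability at least $1-\eps$, the set $\gamma_{n+J}(\Gamma)$ has diameter at most $\eta/2$.

Take $R'\ge R^2$ large. By Proposition~\ref{prop:equi}, with probability $1-O(\eps)$ the point $\gamma_n(y')$ is as close as we wish to some $e\in\Pes_J$. We may thus assume that $\dist(\gamma_{n+j}(y'),e_j)\le\min(\eps_j,\eta/2)$ for all $j\le J$.

\emph{Step 3: descending induction.} We claim that $\dist(\gamma_{n+j},e_j)\le B_j$ on $\Gamma$. This holds for $j=J$. Assume it for $j+1$. Let $z\in\Gamma$ satisfy $\dist(\gamma_{n+j}(z),e_j)<2B_j$. By \eqref{eq:near} there is $x\in E$ within $\eps_j$ of $\gamma_{n+j}(z)$, and $\dist(x,e_j)\le3B_j\le r_j$. By \eqref{eq:inverse},
\[
\dist(\gamma_{n+j}(z),e_j)\le\eps_j+\kappa_j(L_0\eps_j+B_{j+1})=B_j.
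\]
So the subset of $\Gamma$ where the claim holds is open and closed. It contains $y'$, so it is all of $\Gamma$.
\end{proof}

\subsection{Good scales}
Cover $\partial U$ by finitely many charts, and assign to each $x\in\partial U$ a chart in which it stays away from the boundary. Discs $B(x,\rho)$ are taken in that chart.

\begin{lem}\label{lem:scale}
For every $\eps>0$ there is $c>0$ with the following property. For all large $n$, every $x\in\partial U$ outside a set of $\omega$-measure $\eps$ has a radius $\rho$ such that
\[
\omega(B(x,\rho))\ge c\,d^{-n},\qquad \sup_{B(x,8\rho)}G\le c^{-1}d^{-n}.
\]
These radii tend to $0$ uniformly as $n\to\infty$.
\end{lem}

\begin{proof}
Put $t=d^{-n}$, fix a large $M$, and let $F=\{G\ge Mt\}$ and $\rho=\dist(x,F)/8$. Then $\rho\to0$ uniformly on $\partial U$. Call $x$ bad if $G<t$ on $B(x,\rho/2)$. In that case $\mu(B(x,\rho/4))=O(t)$. By Besicovitch's theorem, the bad set is covered by a family of such discs $B(x,\rho/4)$ with bounded overlap. Let $N_0$ be their number.

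Each component of $F$ contains a fixed neighborhood of a point of $S$. So Hardy's inequality \cite{An} holds on the complement of $F$ with a uniform constant, and
\[
N_0(Mt)^2\lesssim\int_{\hat C\setminus F}\frac{(Mt-G)^2}{\dist(\cdot,F)^2}\lesssim\int_{\hat C\setminus F}|\nabla G|^2+(Mt)^2\lesssim Mt.
\]
The last step is Stokes' formula. Hence the bad set has measure $O(1/M)$.

Let $x$ not be bad, and rescale $B(x,8\rho)$ to a fixed disc. There the maps $\gamma_n$ are uniformly bounded, and $d^nG$ is within $O(d^{-j})$ of $d^{-j}\log^+\|f^j\circ\gamma_n\|$. So the rescaled functions $d^nG$ are locally equicontinuous. A limit is nonnegative, vanishes at the center, and reaches $1$ on the closure of $B(x,\rho/2)$. It is therefore not harmonic on $B(x,\rho)$. By compactness $\mu(B(x,\rho))\ge c(M)t$. Finally $d\omega/d\mu>0$ holds $\omega$-almost everywhere, and differentiation of measures lets us replace $\mu$ by $\omega$.
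\end{proof}

\subsection{Auxiliary polynomials}
Let $k=\dim X$, and let $\mathcal R_m$ be the space of forms of degree $m$ modulo the ideal of $\overline X$. Write $\|P\|(x)=|P(x)|/\|x\|^m$ in homogeneous coordinates.

\begin{lem}\label{lem:aux}
Let $\Lambda\geq1$ be an integer. There are integers $i,m$, a dense open set $E^\circ\subset E$ and a nonzero vector subbundle $V$ of $E^\circ\times\mathcal R_m$, defined over $\Qb$, with the following property. Locally uniformly in $e\in E^\circ$, for unit vectors $P\in V_e$ and for $x\in\overline X$ near $e$,
\[
\|P\|(x)\lesssim\dist(x,e)^{\Lambda m}+\dist(f^i(x),g^i(e))^{\Lambda m/d^i}.
\]
\end{lem}

\begin{proof}
Choose $i$ with $d^i>k!\,\Lambda^k\deg X$, and let $m$ be a large multiple of $d^i$. Let $\mathcal I$ be the ideal of the diagonal of $E$ in $E\times\overline X$. Near this diagonal put
\[
\mathcal J=\mathcal I^{\Lambda m}+\big((g^i\times f^i)^*\mathcal I\big)^{\Lambda m/d^i}.
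\]
Let $V$ be the kernel of $\mathcal R_m\otimes\OO_E\to\OO/\mathcal J$, restricted to an open set where the target is locally free and the rank is constant. The estimate is then clear. It remains to see that $V\ne0$.

At a general point $e$, the variety $\overline X$ is normally flat along $E$. So its tangent cone is invariant under translation by $T_eE$. Also $g^i|_E$ is \'etale at $e$. Hence some $u\in(f^i)^*\mm_{g^i(e)}$ has a differential that is nonzero on $T_eE$, and thus on every component of the tangent cone. Then $\mult(\OO_{\overline X,e}/u)=\mult\OO_{\overline X,e}\le\deg X$. By \eqref{eq:length}, the fiber of $\OO/\mathcal J$ at $e$ has dimension at most $(\deg X+o(1))(\Lambda m)^k/d^i$. This is less than $m^k/k!\le\dim\mathcal R_m$.
\end{proof}

\subsection{The limit disc}
\begin{prop}\label{prop:disc}
After passing to an iterate, there are integers $n_l\to\infty$ and embeddings $\phi_l:\D\to\hat C$, whose images shrink to a generic point, such that:
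\begin{enumerate}
\item $\gamma_{n_l}\circ\phi_l$ converges to a map $\gamma:\D\to X$ with $\gamma(0)$ generic in $X$;
\item $d^{n_l}G\circ\phi_l$ converges locally uniformly to a subharmonic function $H$ with $\ddc H\ne0$;
\item there are a generic point $e\in E$ and an irreducible subvariety $\ZZ\subsetneq E\times X$, defined over $\Qb$ and invariant under $g\times f$, that contains $\{e\}\times\gamma(\D)$.
\end{enumerate}
In particular $\ZZ$ dominates both $E$ and $X$.
\end{prop}

\begin{proof}
The mass of $\omega$ is at least $1$. Let $c$ be given by Lemma~\ref{lem:scale} with $\eps=1/10$. Let $l$ be large, and let $n$ be much larger. Consider the points $x$ to which the lemma applies both for $n$, with radius $\rho_0$, and for $n-l$, with radius $\rho$. Put $t=d^{l-n}$. Since $\omega(B(x,4\rho_0))=O(d^{-n})$, we have $4\rho_0\le\rho$.

\emph{A path across the large disc.} Put $R=c'd^l$, with $c'>0$ small in terms of $c$. The potentials of $\omega$ and $\omega_{R/d^n}$ differ by at most $c't$. Testing against a cutoff function gives
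\[
\omega_{R/d^n}(B(x,2\rho))\ge ct/2\gtrsim\omega(B(x,2\rho)).
\]
Apply Proposition~\ref{prop:shadow} with $\eps$ small in terms of $c$, and take $n$ in the resulting sequence. By Besicovitch's theorem, after discarding a set of $x$ of measure $1/10$, the disc $B(x,2\rho)$ contains a point $y$ with a path $\Gamma$ and a point $e_l\in\Pes$ as in \eqref{eq:shadow}. On $B(x,8\rho)$ we have $d^nG\le R/(cc')<R^2$. So $\Gamma$ crosses the annulus between the radii $2\rho$ and $4\rho$. By Beurling's estimate, seen from any point of $B(x,4\rho)$, it has harmonic measure at least an absolute constant $\vartheta>0$ in $B(x,8\rho)$.

\emph{Propagation of smallness.} On $B(x,8\rho)$ we have $\log^+\|\gamma_{n+j}\|\le C_2d^jR$, with $C_2$ independent of $l,n,j$. Fix $\Lambda>C_2/(\vartheta\delta)$, and take $i,m,V$ from Lemma~\ref{lem:aux}. Let $\ZZ_0\subsetneq E\times X$ be the closure of the set of pairs $(e,\xi)$ such that $e\in E^\circ$ and all elements of $V_e$ vanish at $\xi$. By Noetherianity, the forward invariant set
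\[
\ZZ_\infty=\bigcap_{j\ge0}(g\times f)^{-j}(\ZZ_0)
\]
is already the intersection over $j\le j_0$, for some $j_0$. These data do not depend on $l$, and we take $j_1=j_0+i$ above.

Let $j\le j_0$, and let $P\in V_{g^j(e_l)}$ be a unit vector. Note that $g^j(\Pes)$ is a compact subset of $E^\circ$. The subharmonic function $\log|P\circ\gamma_{n+j}|$ is at most $C_2md^jR+O(1)$ on $B(x,8\rho)$. By Lemma~\ref{lem:aux} and \eqref{eq:shadow}, it is at most $(C_2-\Lambda\delta)md^jR+O(1)$ on $\Gamma\cap B(x,8\rho)$. The two-constants theorem gives
\begin{equation}\label{eq:tiny}
\log|P\circ\gamma_{n+j}|\le(C_2-\vartheta\Lambda\delta)\,md^jR+O(1)\quad\text{on }B(x,4\rho).
\end{equation}
The right side tends to $-\infty$ as $l\to\infty$.

\emph{Passing to the limit.} Enumerate as $Q_1,Q_2,\dots$ the polynomials over $\Qb$ that are nonzero on $X$. By Lemma~\ref{lem:jensen} there are $\eta_s>0$ such that $\omega\{|Q_s\circ\gamma_n|<\eta_s\}\le2^{-s}/10$ whenever $Q_s\circ\gamma_n\ne0$. So we may also require that $|Q_s(\gamma_n(x))|\ge\eta_s$ for $s\le l$. As $\omega$ has no atoms, we may further require that $x$ lie in a fixed compact set of generic points.

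For each $l$ choose such $n=n_l$ and $x$, and put $\phi_l(z)=x+2\rho_0z$. Along a subsequence we obtain (1) and (2), and $e_l\to e\in\Pes$. By \eqref{eq:tiny}, $\{e\}\times\gamma(\D)$ lies in $\ZZ_\infty$. Some iterate of the finite map $g\times f$ sends it into a periodic irreducible component $\ZZ$. Shifting $n_l$ and passing to an iterate gives (3).
\end{proof}

\section{Proof of the bound on multiplicities}\label{sec:end}

We show that the conclusion of Proposition~\ref{prop:disc} is impossible. This refutes \eqref{eq:absurd} and proves Theorem~\ref{thm:D} over number fields.

\subsection{Automorphisms}
We compute the degree of $\Phi=(g\times f)|_\ZZ$ in two ways. Let $\mathbb F$ be the algebraic closure of $\C(E)$ in $\C(\ZZ)$. Then $[\mathbb F:\Phi^*\mathbb F]=\deg(g|_E)=d^{\dim E}$. The field $\Phi^*\C(\ZZ)$ is linearly disjoint from $\mathbb F$ over $\Phi^*\mathbb F$. So $\deg\Phi\ge d^{\dim E}$.

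Let $\ZZ^x\subset E$ be the fiber over a general point $x\in X$, and let $j$ be its dimension. Then $j<\dim E$, because $\ZZ\neq E\times X$. Since $f$ is injective, $g$ maps $\ZZ^x$ onto $\ZZ^{f(x)}$ with degree $\deg\Phi$. These two fibers have the same projective degree. So $\deg\Phi=d^j$, a contradiction.

\subsection{Endomorphisms}
Here the disc $\gamma$ lies in one member of an invariant family of subvarieties. We show that the member through $\gamma_{n_l}\circ\phi_l(z)$ must, in the limit, vary with $z$.

\emph{The family.} Let $j<k$ be the dimension of the general fiber of $\ZZ\to E$. The components of the general fibers form an irreducible family in the Chow variety of $\overline X$. Let $B$ be the normalization of its closure. The map $f$ sends general members onto members of the same degree. So $f_*Z=d^j\beta(Z)$ for a surjective morphism $\beta:B\to B$.

Let $M$ be the hyperplane class of the Chow embedding. Its degree on a curve of $B$ is the degree of the $(j+1)$-cycle swept out by the members. Hence $\beta^*M$ is numerically equivalent to $dM$. By \cite[Lemma~2.3]{NZ}, we can replace $M$ by an ample class with $\beta^*M\sim dM$. Thus $\beta$ has a canonical height $\hat h_B$, and a Green current $T_B$ with continuous potentials.

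A general member has $d^{\dim B}$ preimages under $\beta$, each mapped onto it with degree $d^j$. Since $f|_X$ has degree $d^k$, we get $\dim B+j\le k$. The members cover $\overline X$. So there is a dense open set $X^\circ\subset X$ over which the sets
\[
\Fib(x)=\{Z\in B:x\in Z\}
\]
form a finite \'etale cover. After shrinking $X^\circ$, we have $\hat h_B(Z)\lesssim h(x)+1$ for $x\in X^\circ(\Qb)$ and $Z\in\Fib(x)$.

\emph{Lifting the curve.} We have $\beta(\Fib(x))\subset\Fib(f(x))$. For generic $x$, the cardinality of $\beta^i(\Fib(x))$ is constant for $i\geq i_0$. Therefore
\begin{equation}\label{eq:fib}
\beta^{i_0}\big(\Fib(f^i(x))\big)=\beta^{i+i_0}\big(\Fib(x)\big)\qquad(i\ge0).
\end{equation}
By continuity this holds whenever $x$ and $f^i(x)$ both lie in $X^\circ$.

Since $\gamma(0)$ is generic, $\gamma_{n_l}(\hat C)$ meets $X^\circ$ for large $l$. Fix one such index $n_*$. There are a finite cover $\pi:C'\to\hat C$ and morphisms $b_1,\dots,b_s:C'\to B$ over $\Qb$ that enumerate $\Fib(\gamma_{n_*}\circ\pi)$. Let $b$ be one of them. For each large $l$, outside a finite subset of $C'(\Qb)$,
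\[
d^{n_l-n_*}\,\hat h_B\circ b\lesssim d^{n_l}\,\hat h\circ\pi+1,
\]
with a constant independent of $l$. So a sequence of distinct points that is small for $\hat h\circ\pi$ is also small for $\hat h_B\circ b$.

If $b$ were constant, its value would be preperiodic. All $\gamma_{n_l}(\hat C)$ with $n_l\ge n_*$ would then lie in finitely many members defined over $\Qb$, although $\gamma(0)$ is generic. So $b$ is not constant. The equidistribution theorem \cite{Yu} now gives
\begin{equation}\label{eq:prop}
b^*T_B=c_b\,\pi^*\mu,\qquad c_b>0.
\end{equation}

\emph{Conclusion.} Since $e$ is generic, $\gamma(\D)$ lies in a single member $Z$. The set $\gamma^{-1}(X\setminus X^\circ)$ is discrete. Let $\D'\subset\D$ be a small disc avoiding it. There is a local section $\zeta$ of $\Fib$ with $\zeta\circ\gamma\equiv Z$ on $\D'$. For large $l$, the disc $\phi_l(\D)$ avoids the branch points of $\pi$, so $\phi_l$ lifts to a map $\phi_l'$ to $C'$. By \eqref{eq:fib}, along a subsequence and for one of the maps $b$,
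\[
\beta^{i_0}\circ\zeta\circ\gamma_{n_l}\circ\phi_l=\beta^{n_l-n_*+i_0}\circ b\circ\phi_l'\quad\text{on }\D'.
\]
Pull back $T_B$ by both sides. The left side converges to a constant map, so its pullback tends to $0$. By \eqref{eq:prop}, the pullback by the right side tends to $c_bd^{i_0-n_*}\ddc H$. So the continuous function $H$ is harmonic outside a discrete set, hence on $\D$. This contradicts Proposition~\ref{prop:disc}(2).

\subsection{Specialization}\label{sec:spec}
It remains to prove Theorem~\ref{thm:D} and Proposition~\ref{prop:bott} for a complex curve with infinitely many preperiodic points. Spread the data out over a smooth affine variety $T$ over $\Qb$, of dimension $\tau$. We get a family of regular maps, a smooth family of curves $\hat C_s$ with disjoint sections at infinity, and maps $\gamma_n$ defined on the whole family. The Nullstellensatz identities of Lemma~\ref{lem:growth} hold over $\OO(T)$, so that $c_v(s)\le C_3\log^+\|s\|_v+c_v$. In particular
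\begin{equation}\label{eq:family}
|d^n\hat h-h\circ\gamma_n|\lesssim h(s)+1\quad\text{on }\hat C_s(\Qb).
\end{equation}

\begin{lem}
The curve $C_s$ is small for every $s\in T(\Qb)$.
\end{lem}

\begin{proof}
Choose a finite linear projection $\overline T\to\PP^\tau$ sending $s$ to $[1:0:\dots:0]$. On a suitable projective model of the family, let $\bar H$ and $\bar L_n$ be the pullbacks of $\OO(1)$, with its standard metrics, by this projection and by $\gamma_n$. For an automorphism, let $\bar L_n$ be the sum of the pullbacks by $\gamma_n^+$ and $\gamma_n^-$. These adelic line bundles are nef.

The preperiodic points lying above torsion points of $\mathbb G_m^\tau$ are Zariski dense in the family. They have height zero for $\bar H$. By \eqref{eq:family}, their heights for $\bar L_n$ are bounded independently of $n$. So Zhang's inequality \cite{Zh} gives
\[
(\bar L_n+\lambda\bar H)^{\tau+2}\lesssim(L_n+\lambda H)^{\tau+1}
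\]
uniformly in $n$ and $\lambda$. Letting $\lambda\to\infty$ gives $\bar L_n^2\cdot\bar H^\tau=O(d^n)$.

The last $\tau$ coordinates are sections of $\bar H$ of norm at most one, and $\hat C_s$ is a component of their common zero set. By nefness, $(\bar L_n|_{\hat C_s})^2\le\bar L_n^2\cdot\bar H^\tau$. Dividing by $d^{2n}$ shows that $\bar L^2=0$ on $\hat C_s$. By Zhang's other inequality, the essential minimum of the canonical height on $\hat C_s$ is zero.
\end{proof}

Let $p$ be a section at infinity. By Lemma~\ref{lem:zero} and \eqref{eq:family}, the maps $o_n:s\mapsto\gamma_n(p(s))$ satisfy $h\circ o_n\lesssim h+1$, so they have bounded degree. They are therefore determined by their values on some finite subset of $T(\Qb)$. At these parameters the orbits are finite. Hence the sequence $o_n$ is eventually periodic.

Pass to an iterate, shift $n$, and replace $T$ by an open subset of a finite cover. We can then choose coordinates $t_q$ at all $q\in S$ such that $\gamma_0=t_q^{-m_q}(\hat o_q+O(t_q))$, with $f_h(\hat o_q)=\hat o_q$. On every fiber, $G=-m_q\log|t_q|+o(1)$ at $q$.

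Suppose that $a_n(p)/d^n\to0$ along a subsequence. We may assume that along it $a_n(p)=\nu_{n,p}(\ell)$, for a fixed linear form $\ell$ vanishing at $\gamma_0(p)$. Let $\lambda_{n,q}\in\OO(T)$ be the leading coefficient of $\ell\circ\gamma_n$ at $q$, and put
\[
\lambda_n=\prod_{q\in S}\lambda_{n,q}^{m_q}\ne0.
\]
Let $s\in T(\Qb)$ satisfy $\lambda_n(s)\neq0$, and work on $\hat C_s$. Let $\Gamma_{qq'}$ be the constant term of $g_{q'}$ at $q$. This matrix is symmetric, and $\sum_{q'}\Gamma_{qq'}m_{q'}=0$ by our choice of coordinates. Take the constant term of \eqref{eq:jensen} at $q$, multiply by $m_q$, and sum over $q$ and $U$. The terms in $\Gamma_{qq'}$ cancel, and we get
\[
\log|\lambda_n(s)|\le M\deg D\lesssim\log^+\|s\|+1,
\]
uniformly in $n$. By continuity this holds on $T(\C)$. So all the $\lambda_n$ lie in one finite-dimensional subspace of $\OO(T)$. Hence there is $s\in T(\Qb)$ with $\lambda_n(s)\ne0$ for infinitely many $n$ in our subsequence. For these $n$, the multiplicity of $\gamma_n$ at $p(s)$ is at most $a_n(p)$. This contradicts Theorem~\ref{thm:D} for $C_s$, and proves that theorem over $\C$.

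Finally, in the proof of Proposition~\ref{prop:bott}, the quotient of leading coefficients is a regular function on $T$ whose values on $T(\Qb)$ are roots of unity. It is therefore constant, and the same exponents work for all parameters. Multiplicities can only increase under specialization. So, for each $n$, the Taylor coefficients that the proposition requires to vanish do so at every point of $T(\Qb)$, hence identically. This proves Proposition~\ref{prop:bott} over $\C$, and completes the proofs of Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.

\end{document}
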